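\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\cusp}{cusp}
\DeclareMathOperator{\Ell}{ell}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sym}{S}
\newcommand{\C}{\mathbb C}
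\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathfrak H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\p}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\wt}{\widetilde}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Hyperbolicity of singular quotients of polydiscs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a numerical criterion for an irreducible quotient of a polydisc, with
cusps and elliptic points, to satisfy the analytic and algebraic conjectures of
Green, Griffiths and Lang. We show that it holds for all but finitely many
maximal lattices, all dimensions being taken together. As an application, the
conjectures hold for every irreducible quotient of dimension at least $35\,000$,
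and for the Hilbert modular varieties of all but finitely many totally real
fields, with no restriction on the degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Arithmetic quotients of bounded symmetric domains become hyperbolic once a
sufficiently deep level structure is added. They are then of general type
\cite{Mum77}, and their entire curves \cite{Nad89} and their subvarieties not of
general type \cite{Bru20} lie in the boundary. Explicit levels for Hilbert
modular varieties are given in \cite{BT18}.

\medskip

Without level structure, cusps and elliptic points can destroy these properties:
some Hilbert modular surfaces are rational. Tsuyumine \cite{Tsu85} showed that
this is rare. Only finitely many Hilbert modular varieties fail to be of general
type, and none of them has dimension greater than $6$. The following conjecture
\cite{GG80,Lan86} therefore predicts that, over all dimensions together, only
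finitely many of them fail to be hyperbolic modulo a proper subvariety.

\begin{conjecture}\label{GGL}
A complex projective variety of general type has a proper closed algebraic
subset containing all its entire curves and all its positive-dimensional
subvarieties not of general type.
\end{conjecture}

A proof for surfaces has recently been given in \cite{GHX}; the assertion on
entire curves is open in higher dimension. For Hilbert modular varieties of a
\emph{fixed} dimension, it was proved with finitely many exceptions by Rousseau
and Touzet \cite{RT}. Cadorel, Rousseau and Taji \cite{CRT} gave general criteria
for singular quotients (see also \cite{CDG}), and deduced the assertion on
subvarieties, again with finitely many exceptions in each dimension
\cite[Theorem D]{CRT}. These results allow exceptions in every dimension. The
purpose of this article is to obtain a statement which is uniform in the
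dimension, and which covers all irreducible lattices.

\medskip

Our setting is as follows. Let $\HH$ be the upper half-plane, let $n\ge2$, and let
$\Gamma\subset\PSL_2(\R)^n$ be an irreducible lattice. Put $X=\HH^n/\Gamma$. Let
$X^*$ be its Baily--Borel compactification, $\Sigma\subset X^*$ the finite set of
cusps and elliptic points, and $X^\circ=X^*\setminus\Sigma$. Fix a resolution
$\pi:\wt X\to X^*$ obtained by blow-ups over $\Sigma$. We call $X$
\emph{pseudo-hyperbolic} if there is a proper closed algebraic subset
$Z\subset X^*$ such that
\begin{itemize}
\item every non-constant holomorphic map $\C\to X^*$ has its image in $Z$;
\item the resolutions of every positive-dimensional subvariety $Y\not\subset Z$ are
of general type and have big cotangent bundle.
\end{itemize}
In this case $\wt X$ is of general type and satisfies Conjecture \ref{GGL}.

We attach three numbers to $\Gamma$. The first is the normalized volume
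$$
v(\Gamma)=\frac1{(2\pi)^n}\int_X\prod_{j=1}^n
\frac{d\,\mathrm{Re}\,z_j\;d\,\mathrm{Im}\,z_j}{(\mathrm{Im}\,z_j)^2}.
$$
A cusp, once moved to $\infty$, has a lattice of translations $M\subset\R^n$ and a
group of multipliers $V\subset\R_{>0}^n$. An element of $M^+=M\cap\R_{>0}^n$ is
\emph{indecomposable} if it is not a sum of two elements of $M^+$. An element
$\gamma\neq1$ of finite order in $\Gamma$ has a finite centralizer $\Gamma_\gamma$ and a
unique fixed point, around which it rotates the $j$-th factor by an angle
$2\pi x_j$, with $0<x_j<1$. We put
$$
\cusp(\Gamma)=\sum_{\text{cusps}}\ \sum_{\substack{x\in M^+/V\\ \text{indecomposable}}}
\frac{\covol(M)}{x_1\cdots x_n},
\qquad
\Ell(\Gamma)=\sum_{\gamma}\frac1{|\Gamma_\gamma|}\prod_{j=1}^n\frac1{x_j(1+x_j)},
$$
where $\gamma$ runs over the non-trivial conjugacy classes of finite order. Finally,
let $T^\circ$ be the set of tangent vectors to $X^\circ$ on which none of the $dz_j$
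vanishes.

The first result is a criterion in terms of these numbers.

\begin{thma}
Suppose that
\begin{equation}\label{crit}
v(\Gamma)>2^{n+1}\sqrt n\,\bigl(\cusp(\Gamma)+2\Ell(\Gamma)\bigr).
\end{equation}
Then, for some ample line bundle $A$ on $\wt X$, the sections of the bundles
$\Sym^m\Omega_{\wt X}\otimes A^{-1}$ have no common zero in $T^\circ$ over a dense
Zariski open subset of $X^\circ$. Moreover, $X$ is pseudo-hyperbolic.
\end{thma}

The second says that the criterion almost always applies.

\begin{thmb}
Up to conjugacy, and for all $n\ge2$ together, only finitely many maximal
irreducible lattices of $\PSL_2(\R)^n$ violate \eqref{crit}. None does if
$n\ge35\,000$.
\end{thmb}

Combining the two gives the main theorem.

\begin{thmc}
Every irreducible quotient $\HH^n/\Gamma$ of dimension $n\ge35\,000$ is
pseudo-hyperbolic. More generally, for all $n\geq 2$ together:
\begin{enumerate}
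\item there is a finite list of lattices such that $\HH^n/\Gamma$ is
pseudo-hyperbolic unless $\Gamma$ is conjugate to a subgroup of one of them;
\item only finitely many non-compact irreducible quotients are not
pseudo-hyperbolic.
\end{enumerate}
\end{thmc}

In particular, the dimension need not be fixed in \cite[Theorem D]{CRT}.

\begin{thmd}
There is a finite set of totally real number fields with the following property.
If $K$ is any other totally real field, of any degree $n\ge2$, then the Hilbert
modular variety of $K$ is pseudo-hyperbolic. So is $\HH^n/\Gamma$ for every lattice
$\Gamma$ commensurable with $\PSL_2(\cO_K)$.
\end{thmd}

These results are unconditional. We do not prove Conjecture \ref{GGL} for the
remaining quotients of general type, and the bound $35\,000$ is surely far from
optimal.

\medskip

In \cite{CRT}, a modular form of parallel weight is viewed as a symmetric
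differential $F\,(dz_1\cdots dz_n)^\ell$, and suitable forms are found by counting
vanishing conditions as in \cite{Tsu85}. At the cusps, such a count produces a
factor $n^n/n!\approx e^n$ where \eqref{crit} has $2^n$. This difference decides the
problem in large degree. With the arithmetic estimates used below, the factor
$e^n$ would call for root discriminants above $2\sqrt2\,e\pi^2=75.8\ldots$, while
Odlyzko's asymptotic bound is $60.8\ldots$ \cite{Odl90}. The factor $2^n$ calls only
for $4\sqrt2\,\pi^2=55.8\ldots$.

To gain this factor we use sums of modular forms of different, non-parallel
weights, whose poles on $\wt X$ cancel. They are studied in Section \ref{sym}. The
zeros of such a sum in a tangent space are no longer confined to the hyperplanes
$dz_j=0$. In Section \ref{hyp} we remove the unwanted zeros by differentiating
along the fibres of the tangent bundle, in the spirit of Siu's method for
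hypersurfaces \cite{Siu04}. The key point is a multiplicity estimate, Proposition
\ref{multest}, which bounds the number of derivatives needed. Theorem A follows.

The index of a Hilbert modular group in a maximal lattice involves the
$2$-torsion of the narrow class group, which is bounded in Section \ref{class}.
Theorem B is proved in Section \ref{max}, and Theorems C and D in Section
\ref{HMV}.

\section{Symmetric differentials}\label{sym}

In this section we give conditions under which an invariant symmetric
differential extends to $\wt X$, and we count these conditions.

\subsection{Preliminaries}
We refer to \cite{Fre90} for the following facts. The $n$ projections of $\Gamma$ are
injective, so the stabilizer of a point of $\HH^n$ is cyclic, and it is the
centralizer of each of its non-trivial elements. The stabilizer of a cusp at
$\infty$ consists of maps $z\mapsto\eta z+b$ with $\eta\in V$. Non-zero vectors of $M$
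have no zero coordinate. Modulo $V$, the orthant $\R^n_{>0}$ is covered by finitely
many cones spanned by finite subsets of $M^+$ \cite{AMRT}. Hence there are finitely
many indecomposable elements modulo $V$, and they generate the semigroup $M^+$.

Write $\xi_j=dz_j$. For $a\in\N^n$, let $\cM_a$ be the space of holomorphic functions
$F$ on $\HH^n$ such that $F\xi^a$ is $\Gamma$-invariant. These are the modular forms of
weight $2a$. The space of invariant symmetric differentials of degree $m$ is
$$
\cR_m=\bigoplus_{|a|=m}\cM_a\,\xi^a,\qquad |a|=a_1+\dots+a_n .
$$
It is stable under the operators $\theta_j=\xi_j\,\partial/\partial\xi_j$.

Let $P\in\cR_m$. At a cusp, Koecher's principle gives an expansion
$$
P=\sum_\nu e^{2\pi i\pair\nu z}P_\nu(\xi),
$$
where $\nu$ runs over $0$ and the totally positive vectors of the dual lattice
$M^\vee$. At the fixed point of an element $\gamma\neq1$ of finite order, use disc
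coordinates $w_j$ centred at that point, and write
$$
P=\sum_\nu w^\nu P_\nu\Bigl(\frac{dw_1}{w_1},\dots,\frac{dw_n}{w_n}\Bigr).
$$
Here $\nu\in\N^n$ lies in the sublattice of $\Z^n$, of index $|\Gamma_\gamma|$, formed by
the exponents of invariant monomials, and $P_\nu$ has degree at most $\nu_j$ in its
$j$-th variable. In both cases the $P_\nu$ are homogeneous polynomials of degree $m$,
and $\theta_j$ acts on each of them as the $j$-th Euler operator.

For a homogeneous polynomial $p$ of degree $m$ and a vector $x\neq 0$, let $\deg_xp$ be
the degree in $\lambda$ of $p(\xi+\lambda x)$. Thus $\deg_xp=m-\mult_xp$.

\begin{definition}
Let $x$ be either an element of $M^+$ at a cusp, or the vector $(x_j)$ attached to an
element $\gamma\neq 1$ of finite order. Using the corresponding expansion, put
$$
\ord_xP=\inf_\nu\bigl(\pair\nu x-\deg_xP_\nu\bigr).
$$
Let $\ord P$ be the infimum of all these numbers, or $+\infty$ if $\Sigma$ is empty.
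\end{definition}

The degree $\deg_x$ is additive on products, and $\theta_j$ raises it by at most one.
Hence
\begin{equation}\label{rules}
\ord P\ge-m,\qquad \ord(PP')\ge\ord P+\ord P',\qquad \ord(\theta_jP)\ge\ord P-1 .
\end{equation}
At a cusp, $P_{\eta\nu}(\xi)$ is a non-zero multiple of $P_\nu(\eta\xi)$ for $\eta\in V$.
Expanding $p(\xi+\lambda x+\lambda'x')$ shows that $\deg_{x+x'}\le\deg_x+\deg_{x'}$.
Therefore
\begin{equation}\label{superadd}
\ord_{\eta x}P=\ord_xP,\qquad \ord_{x+x'}P\ge\ord_xP+\ord_{x'}P .
\end{equation}

\subsection{Extension theorems}
The description of arcs through a cusp in the next proof is due to Freitag
\cite{Fre80}.

\begin{proposition}\label{extension}
If $P\in\cR_m$ and $\ord P\ge0$, then $P$ extends from $X^\circ$ to a section of
$\Sym^m\Omega_{\wt X}$.
\end{proposition}

\begin{proof}
Let $f$ be a holomorphic map from a small disc, with coordinate $t$, to $X^*$, such
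that $f^{-1}(\Sigma)=\{0\}$. It suffices to show that $f^*P$ is holomorphic at $0$.
Indeed, applying this in a chart of $\wt X$ to all line segments transverse to the
exceptional divisor shows that $P$ extends in codimension one, hence everywhere.

Suppose that $f(0)$ is an elliptic point. Lift $f$ to a multivalued map into the
polydisc, with monodromy $\gamma$. If $\gamma=1$, the lift is holomorphic at $0$ and we
are done. Otherwise $w_j=t^{x_j}g_j(t)$, and $g_j$ is holomorphic at $0$ because
$|g_j|\le|t|^{-x_j}$. Then
$$
f^*P=\sum_\nu t^{\pair\nu x}\,g^\nu P_\nu\Bigl(\frac xt+\frac{g'}g\Bigr)\,dt^m .
$$
As $P_\nu$ has degree at most $\nu_j$ in the $j$-th variable, $g^\nu P_\nu(x/t+g'/g)$ is a
polynomial in $g$, $g'$ and $1/t$. Its degree in $1/t$ is at most
$\deg_xP_\nu\le\pair\nu x$. So every term of the series is holomorphic.

Suppose that $f(0)$ is a cusp. Put $t=e^{2\pi i\tau}$ and lift $f$ to a map $z(\tau)$
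with $z(\tau+1)=\eta z(\tau)+x$. By the Schwarz lemma, the distance from $z_j(\tau)$ to
$z_j(\tau+1)$ tends to $0$ with $t$. Thus $\eta=1$ and $x\in M$. Also $x\neq0$, since
otherwise $z$ would extend to $t=0$ with values in $\HH^n$. The function
$\exp(2\pi iz_j/|x_j|)$ is bounded and has no zero on the punctured disc, and its
winding number is the sign of $x_j$. It follows that $x\in M^+$ and $z=x\tau+g(t)$,
with $g$ holomorphic at $0$. Then
$$
f^*P=\sum_\nu t^{\pair\nu x}e^{2\pi i\pair\nu g}\,
P_\nu\Bigl(\frac x{2\pi it}+g'\Bigr)\,dt^m ,
$$
and again every term is holomorphic.

In both cases the series converges uniformly on a small circle, hence inside it.
\end{proof}

\begin{proposition}\label{count}
Let $m,r\ge0$ and $s=m+r$. As $s\to\infty$, the subspace of $\cR_m$ defined by
$\ord P\ge r$ has codimension at most
$$
\bigl(\cusp(\Gamma)+2\Ell(\Gamma)+o(1)\bigr)\frac{s^{2n-1}}{(2n-1)!}.
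$$
\end{proposition}

\begin{proof}
By \eqref{superadd}, it is enough to impose $\ord_xP\ge r$ for the finitely many $x$
occurring in the sums $\cusp(\Gamma)$ and $\Ell(\Gamma)$. This condition means that
$\mult_xP_\nu\ge s-\pair\nu x$ for all $\nu$. Since $P_\nu$ is homogeneous and $x_1\neq0$,
it amounts to the linear equations
$$
\partial^\beta P_\nu(x)=0\qquad\text{for }\beta\in\{0\}\times\N^{n-1},\quad
\pair\nu x+|\beta|<s .
$$
At a cusp, the pairs $(\nu,\beta)$ are lattice points in a simplex of dimension
$2n-1$. Their number is asymptotic to
$$
\frac{\covol(M)}{x_1\cdots x_n}\cdot\frac{s^{2n-1}}{(2n-1)!}.
$$
At an elliptic point, the equation is automatic unless $\alpha=\nu-\beta$ has
non-negative entries. The remaining pairs lie in the simplex
$\pair\alpha x+\sum_{j\ge2}(1+x_j)\beta_j<s$, so their number is asymptotic to
$$
\frac{1+x_1}{|\Gamma_\gamma|}\prod_{j=1}^n\frac1{x_j(1+x_j)}\cdot\frac{s^{2n-1}}{(2n-1)!}.
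$$
We conclude using $1+x_1<2$.
\end{proof}

\section{Base loci and hyperbolicity}\label{hyp}

We now prove Theorem A. The main step is to show that high multiplicity along a
multivalued field of directions in $T^\circ$ imposes many conditions on $\cR_m$.

\subsection{A multiplicity estimate}
We need modular forms whose weights are almost concentrated on one factor.

\begin{lemma}\label{coordinates}
Let $X_1\subset X^\circ$ be a dense Zariski open set and let $0<v'<v(\Gamma)$. There are
forms $f_j\in\cM_{a^{(j)}}$ for $1\le j\le n$, whose weights have the same sum
$|a^{(j)}|=\kappa>0$, a finite set $S\subset X_1$, and an integer $b_0$, such that:
\begin{enumerate}
\item $f_1,\dots,f_n$ are local coordinates centred at each point of $\HH^n$ above $S$;
\item $|S|\ge v'\kappa^n$;
\item the evaluation map $\cM_b\to\C^S$, at chosen lifts of the points of $S$, is
surjective whenever all $b_j\ge b_0$.
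\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma'\subset\Gamma$ be a neat normal subgroup of finite index, and put
$G=\Gamma/\Gamma'$. Let $Y$ be a smooth projective toroidal compactification of
$\HH^n/\Gamma'$ on which $G$ acts \cite{AMRT}. Its logarithmic cotangent bundle is the
sum of the line bundles $L_j$ generated by the $dz_j$. By \cite{Mum77}, their
intersection numbers are computed by the invariant Chern forms. Thus
$L_1\cdots L_n=|G|\,v(\Gamma)$, and $L_j$ has non-negative degree on curves not
contained in the boundary. Near the boundary $L_j$ has constant transition
functions. Hence $L_j$ is nef. There are also an integer $\ell_0>0$ and an effective
$G$-invariant boundary divisor $E$ such that $H=\ell_0(L_1+\dots+L_n)-E$ is ample.

Fix a large integer $t$. For $r$ large and divisible, the bundles $r(tL_j+H)$ descend
to very ample bundles on $Y/G$. Let the $f_j$ be general sections of these. They are
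modular forms for $\Gamma$, with $\kappa=r(t+n\ell_0)$. By Bertini's theorem their
divisors meet transversally in a finite subset $S$ of $X_1$. By nefness,
$|S|\ge(rt)^nv(\Gamma)$. This gives (1), and (2) if $t$ is large enough.

Let $S'\subset Y$ be the preimage of $S$. It consists of free orbits. By Fujita's
vanishing theorem \cite[Theorem 1.4.35]{Laz04}, there is $k_0$ such that
$H^1(Y,\mathcal I_{S'}\otimes\cO(k_0H+D))=0$ for every nef $D$. Take $b_0=k_0\ell_0$ and
$D=\sum(b_j-b_0)L_j$. Then the sections of $\sum b_jL_j$ take arbitrary values on
$S'$. Averaging over $G$ gives (3).
\end{proof}

The next proof is an argument on leading terms, as in the theory of Okounkov
bodies. Multiplication by $f_j\xi^{a^{(j)}}$ produces new elements of the ring
$\bigoplus\cR_m$, but it does not raise multiplicities in the fibres of $T^\circ$.

\begin{proposition}\label{multest}
Let $\cB\subset T^\circ$ be a closed algebraic subset which dominates $X^\circ$. Let
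$I_k\subset\cR_{3k}$ be the space of those $P$ such that, for every $(p,\xi)\in\cB$, the
polynomial $P(p,\cdot)$ has multiplicity greater than $k$ at $\xi$. Then
$$
\liminf_{k\to\infty}\frac{\codim I_k}{k^{2n-1}}\ge\frac{2^{n-1}\,v(\Gamma)}{n!\,(n-1)!}.
$$
\end{proposition}

\begin{proof}
By generic smoothness, there is a dense Zariski open set $X_1$ near each point of
which $\cB\to X^\circ$ has a holomorphic section. Apply Lemma \ref{coordinates}, and
put $g_j=f_j\xi^{a^{(j)}}\in\cR_\kappa$. For each $b$ with all $b_j\ge b_0$, choose a
subspace $U_b\subset\cM_b$ which maps isomorphically onto $\C^S$. Let $W$ be the
external direct sum of the $U_b$ over all pairs $(y,b)\in\N^n\times\N^n$ with
$$
b_j\ge b_0,\qquad |b|\le k,\qquad \kappa|y|+|b|=3k .
$$
To an element $(F_{y,b})$ of $W$ we associate
$$
P=\sum_yg^yQ_y\in\cR_{3k},\qquad Q_y=\sum_bF_{y,b}\,\xi^b .
$$

We claim that $P\notin I_k$ if $(F_{y,b})\neq0$. Choose $\lambda\in\Z_{>0}^n$ such that
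$\pair\lambda y$ takes distinct values on the finitely many $y$ involved. Among those
with $Q_y\ne0$, take the $y$ which minimizes it. By the choice of the $U_b$, there is
a point $p$ above $S$ such that the polynomial $Q_y(p,\cdot)$ is non-zero. Let $z(t)$
be the arc through $p$ defined by $f_j=t^{\lambda_j}$, and let $\xi(z)$ be a section of
$\cB$ near $p$. As $t\to0$,
$$
t^{-\pair\lambda y}P(z(t),\xi)\longrightarrow \xi^{\sum y_ja^{(j)}}\,Q_y(p,\xi).
$$
If $P\in I_k$, the left-hand side has multiplicity greater than $k$ at $\xi(z(t))$.
So the limit has multiplicity greater than $k$ at $\xi(p)$. But the monomial does not
vanish at $\xi(p)\in T^\circ$, and $Q_y(p,\cdot)$ is a non-zero polynomial of degree at
most $k$. This contradiction proves the claim.

Hence $\codim I_k\ge\dim W$. Counting the pairs $(y,b)$ according to $u=|b|$ gives
$$
\dim W\sim\frac{|S|}{\kappa^n}\int_0^k\frac{u^{n-1}(3k-u)^{n-1}}{(n-1)!^2}\,du
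\ \ge\ v'\,\frac{k^n(2k)^{n-1}}{n!\,(n-1)!}.
$$
It remains to let $v'$ tend to $v(\Gamma)$.
\end{proof}

\subsection{Holomorphic foliations}
The directions outside $T^\circ$ are handled by the following fact, due to Rousseau
and Touzet \cite{RT}. We include a short proof.

\begin{lemma}\label{leaves}
Let $Y$ be $\C$ or a compact connected Riemann surface, and let $f:Y\to X^*$ be a
non-constant holomorphic map. Then no $dz_j$ vanishes identically along $f$.
\end{lemma}

\begin{proof}
The set $f^{-1}(\Sigma)$ is discrete, so bounded subharmonic functions on its
complement $Y^\circ$ are constant. Lift $f$ to a map $z$ from the universal cover of
$Y^\circ$ to $\HH^n$, with monodromy group $\Lambda\subset\Gamma$. Suppose that $z_1$, say, is
constant. The first projection of $\Lambda$ then fixes a point, so $\Lambda$ is abelian.
No element of $\Lambda$ has a parabolic component, because $\Gamma$ is arithmetic
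\cite{Mar91} and the squared traces of the components are Galois conjugate. Thus
the $j$-th projection of $\Lambda$ is conjugate to a group of rotations of the disc or
of dilations of $\HH$. Accordingly, $|w_j|$ or $\arg z_j$ defines a bounded subharmonic
function on $Y^\circ$. It is constant, so $z_j$ is constant for all $j$, a
contradiction.
\end{proof}

\subsection{Proof of Theorem A}
Choose $\ell$ such that $\cM_{(\ell,\dots,\ell)}$ embeds $X^*$ in a projective space, with
hyperplane bundle $\cO(1)$. Let $\cB\subset T^\circ$ be the set of common zeros of all
$Q\in\bigcup_m\cR_m$ with $\ord Q\ge n\ell$. It is algebraic by Proposition
\ref{extension}.

Suppose that $\cB$ dominates $X^\circ$. Let $P\in\cR_{3k}$ satisfy $\ord P\ge k+n\ell$. By
\eqref{rules}, all the $\theta^\beta P$ with $|\beta|\le k$ vanish on $\cB$. The $\theta_j$ are
the coordinate vector fields for the local coordinates $\log\xi_j$ on the fibres of
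$T^\circ$, so $P\in I_k$. Propositions \ref{count} and \ref{multest} now give
$$
\frac{2^{n-1}v(\Gamma)}{n!\,(n-1)!}\le
\frac{4^{2n-1}}{(2n-1)!}\bigl(\cusp(\Gamma)+2\Ell(\Gamma)\bigr).
$$
Since $\binom{2n-1}n\ge4^{n-1}/\sqrt n$, this contradicts \eqref{crit}. So the union $Z$
of $\Sigma$ and of the closure of the image of $\cB$ is a proper algebraic subset of
$X^*$.

Let $Q\in\cR_m$ satisfy $\ord Q\ge n\ell$. For every $F\in\cM_{(\ell,\dots,\ell)}$, the
product $Q\cdot F(\xi_1\cdots\xi_n)^\ell$ extends to $\wt X$, by \eqref{rules} and
Proposition \ref{extension}. These forms $F$ generate $\cO(1)$, so multiplication by
$Q$ defines a morphism $\pi^*\cO(1)\to\Sym^{m+n\ell}\Omega_{\wt X}$. There are $r>0$ and an
effective exceptional divisor $E$ such that $A=\pi^*\cO(r)\otimes\cO(-E)$ is ample. The
$r$-th power of our morphism gives a section of
$\Sym^{r(m+n\ell)}\Omega_{\wt X}\otimes A^{-1}$ with the same zeros in $T^\circ$ as $Q$. This
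proves the first assertion, over $X^*\setminus Z$.

Let $f:\C\to X^*$ be non-constant, with image not contained in $Z$. It lifts to $\wt X$.
By Lemma \ref{leaves}, for general $t$ we have $f(t)\notin Z$ and $f'(t)\in T^\circ$. So
one of our sections does not vanish on $f'$. This is impossible, since a symmetric
differential with values in the inverse of an ample bundle vanishes along every
entire curve \cite[Corollary 7.9]{Dem97}.

Let $Y\not\subset Z$ be a subvariety of positive dimension, and let $\wt Y$ be a
resolution of $Y$ which maps to $\wt X$. By Lemma \ref{leaves}, applied to a general
curve in $Y$, a general tangent vector to $Y$ lies in $T^\circ$. So some
$\Sym^m\Omega_{\wt Y}$ contains the pull-back of $A$, which is a big line bundle. Hence
$\Omega_{\wt Y}$ is big. Finally, a projective manifold is of general type as soon as a
tensor power of its cotangent bundle contains a big line bundle, by the theorem of
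Campana and P\u aun \cite{CP19}. \qed

\section{Class numbers and discriminants}\label{class}

Let $K$ be a totally real field of degree $N$ and discriminant $d$. Let $\Cl$ and $\Cl^+$
be its class group and its narrow class group, and let $h_2$ and $h_2^+$ be the orders
of their quotients $\Cl/2$ and $\Cl^+/2$ by the squares. The theorem of Armitage and
Fr\"ohlich \cite{AF67,Ori76} states that
\begin{equation}\label{AF}
h_2^+\le2^{N/2}h_2 .
\end{equation}
In this section and the next we put
$$
\eps=0.002,\qquad\sigma=1+\eps,\qquad \Delta=\tfrac12\log\bigl(d/60^N\bigr)+1002 .
$$
For a prime ideal $\p$ we write $q=\Nm\p$ and $Q=q^\sigma$.

The first inequality below is a discriminant bound of Odlyzko's type \cite{Odl90}.
The proof is a variant of Zimmert's method of twin classes \cite{Zim81}, which was
applied to asymptotic bounds for class numbers in \cite[Proposition 7.1]{TV02}. We
need a version which keeps track of the small primes.

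\begin{proposition}\label{classbound}
We have
$$
\sum_\p\frac{\log q}{Q-1}\le\Delta,\qquad
h_2\le e^{1.004\Delta}\prod_\p\Bigl(1+\frac1Q\Bigr)\exp\Bigl(-\frac{2\log Q}{Q^2-1}\Bigr).
$$
In particular $\Delta\ge0$.
\end{proposition}

\begin{proof}
In this proof $\Gamma$ is Euler's function and $\psi=\Gamma'/\Gamma$. Let $C$ be a non-empty
set of ideal classes, $\zeta(s,C)$ its partial zeta function, and $C'$ the product of
$C^{-1}$ with the class of the different. By Hecke's theorem, the function
$$
\Xi(s,C)=s(s-1)(d\pi^{-N})^{s/2}\,\Gamma(s/2)^N\zeta(s,C)
$$
is entire and bounded in vertical strips, and $\Xi(1-s,C)=\Xi(s,C')$. We have
$|\zeta(\sigma+it,C)|\le\zeta(\sigma,C)$. The product formula for $\Gamma$ and the identity
$\log|1+it/c|=\int_0^\infty(1-\cos tu)e^{-cu}\,du/u$ then give
$$
\log\frac{|\Xi(\sigma+it,C)|}{\Xi(\sigma,C)}\le\int_0^\infty(\cos tu-1)\,k(u)\frac{du}u,
\qquad k(u)=\frac{Ne^{-\eps u}}{2\sinh u}-e^{-\sigma u}-e^{-\eps u}.
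$$
Let $w=2\sigma-1=1.004$ be the width of the strip $1-\sigma\le x\le\sigma$. The function
$$
H(x+it)=\int_0^\infty\Bigl(\cos(tu)\frac{\cosh((x-\frac12)u)}{\cosh(wu/2)}-1\Bigr)k(u)\frac{du}u
$$
is continuous on this strip, harmonic inside, and $O(1+t^2)$. The
Phragm\'en--Lindel\"of principle yields
$$
\log\frac{|\Xi(x,C)|}{\Xi(\sigma,C)}\le
H(x)-\frac{\sigma-x}w\log\frac{\zeta(\sigma,C)}{\zeta(\sigma,C')}
\qquad(1-\sigma\le x\le\sigma),
$$
with equality at $x=\sigma$. Put $\lambda_C=-\zeta'(\sigma,C)/\zeta(\sigma,C)\ge0$. Comparing
left derivatives at $\sigma$, we get
$$
\lambda_C+\frac1w\log\frac{\zeta(\sigma,C)}{\zeta(\sigma,C')}\le
\frac1\sigma+\frac1\eps+\frac12\log\frac d{\pi^N}+\frac N2\psi\Bigl(\frac\sigma2\Bigr)-H'(\sigma).
$$
By concavity, $\psi(\sigma/2)\le\psi(1/2)+\pi^2\eps/4$. Moreover,
\begin{align*}
H'(\sigma)=\int_0^\infty\tanh(wu/2)\,k(u)\,du
&\ge N\int_0^\infty\frac{1-\eps u}{4\cosh^2(u/2)}\,du-\frac1\sigma-\frac1\eps\\
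&=N\Bigl(\frac12-\eps\log2\Bigr)-\frac1\sigma-\frac1\eps .
\end{align*}
Since $\log\pi-\psi(1/2)+1-\eps(\pi^2/4+2\log2)=4.100\ldots>\log60$, we obtain
\begin{equation}\label{twin}
w\lambda_C+\log\zeta(\sigma,C)-\log\zeta(\sigma,C')\le w\Delta .
\end{equation}
For $C=\Cl$ this is the first inequality.

Now let $C$ be a coset of $\Cl^2$; then so is $C'$. Choose an integral ideal
$\mathfrak a$ with class in $C$ at random, with probability
$\Nm(\mathfrak a)^{-\sigma}/\zeta(\sigma,C)$. Its entropy is
$\sigma\lambda_C+\log\zeta(\sigma,C)$. Write $\mathfrak a=\mathfrak a_0\mathfrak b^2$ with
$\mathfrak a_0$ squarefree. Then $\mathfrak b$ has the law
$\Nm(\mathfrak b)^{-2\sigma}/\zeta_K(2\sigma)$, whose entropy is
$$
\mathcal E=\log\zeta_K(2\sigma)+\sum_\p\frac{2\log Q}{Q^2-1}.
$$
As $\mathfrak b$ is a function of $\mathfrak a$, we have
$\mathcal E\le\sigma\lambda_C+\log\zeta(\sigma,C)$. Since $\sigma\le w$, inequality \eqref{twin}
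gives $\zeta(\sigma,C')\ge e^{\mathcal E-w\Delta}$. Summing over the $h_2$ cosets, we find
$h_2\le e^{w\Delta-\mathcal E}\zeta_K(\sigma)$. This is the second inequality.
\end{proof}

\section{Maximal lattices}\label{max}

By Margulis' arithmeticity theorem \cite{Mar91} and Borel's description
\cite{Bor81}, every irreducible lattice is contained in a maximal one, and every
maximal one is obtained as follows. Let $K$ be a totally real field of degree
$N\ge n$, and let $B$ be a quaternion algebra over $K$ split at exactly $n$ real places.
Let $R$ be the set of finite primes at which $B$ ramifies. Let $S$ be a finite set of
other primes, and put $T=R\cup S$. Put $G=B^\times/K^\times$, and let $G^+$ be the
subgroup of elements with totally positive reduced norm. Let
$U_\p\subset G_\p=B_\p^\times/K_\p^\times$ be the whole group if $\p\in R$, the stabilizer of an
unoriented edge of the Bruhat--Tits tree if $\p\in S$, and the stabilizer of a vertex
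otherwise, in such a way that $U=\prod U_\p$ is open in the finite adelic group
$\widehat G$. The lattice is
$$
\Gamma=G^+\cap U .
$$
We estimate its three invariants, keeping the notation of Section \ref{class}.

\subsection{The volume}
Let $\cC$ be the quotient of $\Cl^+/2$ by the classes of the primes of $T$. Let
$\mathcal S_T\subset K^\times/K^{\times2}$ be the group of totally positive classes whose
valuations outside $T$ are even. The group $\mathrm{Sel}$ of all classes with even
valuations everywhere has order $2^Nh_2$, and there are exact sequences
\begin{gather*}
1\to\mathcal S_\emptyset\to\mathrm{Sel}\to\{\pm1\}^N\to\Cl^+/2\to\Cl/2\to1,\\
1\to\mathcal S_\emptyset\to\mathcal S_T\to(\Z/2)^T\to\Cl^+/2\to\cC\to1 .
\end{gather*}
Hence $|\mathcal S_\emptyset|=h_2^+$ and $|\mathcal S_T|=2^{|T|}|\cC|$. The reduced norm maps
$\Gamma$ to $\mathcal S_T$. Its kernel $\Gamma^1$ is the image of the group of units of norm one
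in an Eichler order of level $\prod_{\p\in S}\p$. Shimizu's formula \cite{Shi65} (see
\cite[Chapter 39]{Voi21}) reads
$$
v(\Gamma^1)=\frac{2^{n+1}d^{3/2}\zeta_K(2)}{(4\pi^2)^N}\prod_{\p\in R}(q-1)\prod_{\p\in S}(q+1).
$$
Therefore
\begin{equation}\label{volume}
v(\Gamma)\ge\frac{2^{n+1}d^{3/2}\zeta_K(2)}{(4\pi^2)^N\,|\cC|}
\prod_{\p\in R}\frac{q-1}2\prod_{\p\in S}\frac{q+1}2 .
\end{equation}

\subsection{Cusps}

\begin{lemma}\label{cusps}
We have $\cusp(\Gamma)=0$ unless $B=M_2(K)$. In that case
$$
\cusp(\Gamma)\le d^{(1+3\eps)/2}\zeta_K(\sigma).
$$
\end{lemma}

\begin{proof}
If $B$ is a division algebra, then $X$ is compact. Let $B=M_2(K)$, and let $\tau_b$ denote
the translation by $b$. The pairs formed by a cusp and an element of $M^+/V$
correspond to the $\Gamma$-conjugacy classes of elements $g^{-1}\tau_1g\in\Gamma$, with
$g\in G^+$. If we use $g$ to move the cusp to $\infty$, then $x=1$ and
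$$
M=\{b\in K:\tau_b\in gUg^{-1}\}=\mathfrak b^{-1}
$$
for an integral ideal $\mathfrak b$. So $\covol(M)/x_1\cdots x_n=\sqrt d/\Nm\mathfrak b$.

The ideal $\mathfrak b$ determines the conjugacy class. Indeed, two vertices, or two
edges, of the tree which have the same stabilizer in the group of $\p$-adic
translations lie in one orbit of this group. So if $g$ and $g'$ give the same ideal,
then $g'\in\tau_bgU$ for some finite adele $b$. By density we may take $b\in K$, and then
$g'\in\tau_bg\Gamma$.

It remains to show that $\Nm\mathfrak b\le d^{3/2}$ when $1$ is indecomposable in $M$, for
the sum of $1/\Nm\mathfrak b$ over these ideals is then at most
$d^{3\eps/2}\zeta_K(\sigma)$. We adapt an argument of Kala and Yatsyna \cite{KY23}. Let
$y\in M^+$ have minimal norm. No non-zero $y'\in M$ satisfies $|y'_j|<y_j$ for all $j$,
since one of the elements $y\pm y'$ of $M^+$ would have smaller norm. By Minkowski's
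theorem, $\Nm y\le\sqrt d/\Nm\mathfrak b$. If $\Nm\mathfrak b>d^{3/2}$, then
$(\Nm y)^{-1/2}>\sqrt d$. Minkowski's theorem now gives a non-zero $\beta\in\cO_K$ with
$y_j\beta_j^2<1$ for all $j$, and $1=y\beta^2+(1-y\beta^2)$ is decomposable.
\end{proof}

\subsection{Elliptic points}
The following estimate rests on Eichler's method of counting embeddings of
quadratic orders; see \cite[Chapter 30]{Voi21}.

\begin{lemma}\label{elliptic}
We have
\begin{multline*}
\Ell(\Gamma)\le\frac{72N^3h_2^+}{|\cC|}\,15^{\eps N}d^{(1+\eps)/2}\\
\times\prod_{\p\notin T}\frac Q{Q-1}\prod_{\p\in S}\Bigl(\frac Q{Q-1}+\frac{\sqrt Q}2\Bigr)
\prod_{\p\in R}\Bigl(\frac Q{Q+1}+\frac{\sqrt Q}2\Bigr).
\end{multline*}
\end{lemma}

\begin{proof}
Let $\gamma\in\Gamma\setminus\{1\}$ have finite order, and represent it by $u\in B^\times$. The
field $F=K(u)$ is a CM extension of $K$. Let $\mathfrak d$ be its relative discriminant
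and $\chi$ its quadratic character. The quotient $u/\bar u$ is a root of unity. The
conjugates of
$$
\delta=-(u-\bar u)^2/u\bar u\in\cO_K
$$
lie in $(0,4]$, and at the $n$ split places they are the numbers $4\sin^2\pi x_j$. Let
$T_\gamma\subset T$ be the set of primes at which $\nr u$ has odd valuation. We first bound
the contribution to $\Ell(\Gamma)$ of the elements which are $G$-conjugate to $\gamma$.

\medskip\noindent\emph{Step 1: reduction to local terms.}
Let $J=\widehat F^\times/\widehat K^\times$. Give each local factor $J_\p$ the Haar measure for
which the image of the units has volume $1$, and put
$$
O_\p=\sum_y\frac1{\vol(\mathrm{Stab}_{J_\p}y)},\qquad
I_\p=O_\p\,q^{(v_\p(\mathfrak d)-v_\p(\delta))/2},
$$
where $y$ runs over the $J_\p$-orbits of fixed points of $\gamma$ in $G_\p/U_\p$.

The centralizer of $\gamma$ in $G^+$ is $F^\times/K^\times$. So $g^{-1}\gamma g\mapsto gU$ injects
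the set of $\Gamma$-classes in $\Gamma$ which are $G^+$-conjugate to $\gamma$ into the set of
$F^\times$-orbits of fixed points of $\gamma$ in $\widehat G/U$. It identifies centralizers
with stabilizers, and its image lies in the trivial fibre of
$\nr:\widehat G/U\to\cC$. Each $J$-orbit meets this fibre in at most one orbit of
$J_1=\ker(J\to\cC)$. By class field theory, $[J:J_1]\ge|\cC|/2$. Hence the sum of
$1/|\Gamma_{\gamma'}|$ over these classes $\gamma'$ is at most
$$
\frac2{|\cC|}\vol(F^\times\backslash J)\prod_\p O_\p .
$$
The kernel of $\Cl_K\to\Cl_F$ has order at most $2$ \cite[Theorem 10.3]{Was97}, so the
class number formula gives
$$
\vol(F^\times\backslash J)=\frac{|\mathrm{coker}(\Cl_K\to\Cl_F)|}{[\cO_F^\times:\cO_K^\times]}
\le\frac{4\sqrt{d\Nm\mathfrak d}}{(2\pi)^N}L(1,\chi).
$$
The group $G/G^+$ embeds in $\{\pm1\}^n$. It permutes transitively the $G^+$-classes in the
$G$-class of $\gamma$, replacing the corresponding $x_j$ by $1-x_j$. Now
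$$
\frac1{x(1+x)}+\frac1{(1-x)(2-x)}\le
\sum_{k\ge0}(-1)^k\Bigl(\frac1{k+x}+\frac1{k+1-x}\Bigr)=\frac\pi{\sin\pi x},
$$
because the left-hand side is the sum of the first two terms of this alternating
series. Also $\sqrt{\Nm\delta}/(2\pi)^N\le\prod_{j\le n}(\sin\pi x_j)/\pi$. So the $G$-class of
$\gamma$ contributes at most
\begin{equation}\label{oneclass}
\frac{8\sqrt d}{|\cC|}\,L(1,\chi)\prod_\p I_\p .
\end{equation}

\medskip\noindent\emph{Step 2: the local terms.}
Suppose that $\p\in T_\gamma$. As $u/\bar u$ is a unit, $F_\p$ is a ramified field, and we can
scale $u$ to be a uniformizer. Then $v_\p(\mathfrak d)=v_\p(\delta)+1$. There is exactly one
fixed point; for $\p\in S$ it is the edge which $\gamma$ inverts. Its stabilizer is $J_\p$,
of volume $2$. Thus $I_\p=\sqrt q/2$.

Suppose that $\p\notin T_\gamma$. We can scale $u$ to be a unit. If the order $\cO_\p[u]$ has
conductor $\p^f$, then $v_\p(\delta)=v_\p(\mathfrak d)+2f$ and $I_\p=q^{-f}O_\p$. There are three
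cases.
\begin{itemize}
\item Let $\p\notin T$. The $J_\p$-orbits of vertices correspond to the orders of $F_\p$, of
conductor $\p^i$, and $\gamma$ fixes those with $i\le f$. Computing the indices of the unit
groups, we find $O_\p=1+\sum_{i=1}^fq^i(1-\chi(\p)/q)$.
\item Let $\p\in S$. A fixed edge has both ends fixed. A vertex with $i\ge1$ has a unique
neighbour of conductor $\p^{i-1}$, and has the same stabilizer as the edge joining
them. The remaining edges join two vertices with $i=0$. They contribute $1$, $0$ or
$1/2$ according as $\p$ is split, inert or ramified in $F$. So $O_\p$ is at most the
previous value.
\item Let $\p\in R$. Then $O_\p=1$ if $\p$ is inert, and $O_\p=1/2$ if $\p$ is ramified.
\end{itemize}
Put $L_\p=(1-\chi(\p)/Q)^{-1}$. In the third case, $I_\p L_\p\le Q/(Q+1)$. In the first two
cases, if $\p\nmid\delta$ then $I_\p\le1$ and $I_\p L_\p\le Q/(Q-1)$. If $\p\mid\delta$, then
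$$
I_\p L_\p\le\frac{q-\chi(\p)}{q-1}\cdot\frac Q{Q-\chi(\p)}\le e^\eps\frac Q{Q-1},
$$
since the logarithmic derivative of $(q^s-1)/(q^s-\chi(\p))$ is at most $1$ for $s\ge1$.
As $\Nm\delta\le4^N$, at most $2N$ primes divide $\delta$.

\medskip\noindent\emph{Step 3: summation.}
The completed function
$(d\Nm\mathfrak d)^{s/2}\bigl(\pi^{-(s+1)/2}\Gamma(\frac{s+1}2)\bigr)^NL(s,\chi)$ is
non-decreasing for $s\ge1$, by its Hadamard product. Its gamma factor decreases on
$[1,\sigma]$. Hence $L(1,\chi)\le(d\Nm\mathfrak d)^{\eps/2}\prod_\p L_\p$. By Step 2,
$\Nm\mathfrak d\le4^N\prod_{\p\in T_\gamma}q$. As $2e^2<15$, the quantity \eqref{oneclass} is at
most
$$
\frac8{|\cC|}\,15^{\eps N}d^{(1+\eps)/2}\prod_{\p\in T_\gamma}\frac{\sqrt Q}2
\prod_{\p\in R\setminus T_\gamma}\frac Q{Q+1}\prod_{\p\notin R\cup T_\gamma}\frac Q{Q-1}.
$$

By the Skolem--Noether theorem, the $G$-class of $\gamma$ is determined by
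$\nr u\in\mathcal S_T$ if $\gamma$ has order $2$, and by $\delta$ otherwise. The order $m$ of
$\gamma$ satisfies $\varphi(m)\le2N$, so $m\le8N^2$, and each $m$ allows at most $N$ values of
$\delta$. So at most $h_2^++8N^3\le9N^3h_2^+$ classes have a given set $T_\gamma$. Summing over
the subsets of $T$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem B}
Let $\Theta$ be the quotient of the right-hand side of \eqref{crit} by $v(\Gamma)$. We want
$\Theta<1$. Put
$$
b(q)=\frac2{q-1}\Bigl(\frac Q{Q+1}+\frac{\sqrt Q}2\Bigr),\qquad
\rho(q)=\max\Bigl(\frac Q{Q-1},\,b(q)\Bigr).
$$
Since $q\le Q$, we have $\frac2{q+1}\bigl(\frac Q{Q-1}+\frac{\sqrt Q}2\bigr)\le b(q)$. Put also
$d_0=e^{2004}d=60^Ne^{2\Delta}$. As $\Delta\ge0$, both $d^{3\eps/2}$ and $15^{\eps N}d^{\eps/2}$ are
at most $d_0^{0.003}$. Combining \eqref{volume} with Lemmas \ref{cusps} and
\ref{elliptic}, and using $|\cC|\le h_2^+$ and $n\le N$, we get
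$$
\Theta\le146\,N^{7/2}e^{2004}\,\frac{(4\pi^2)^N\,h_2^+}{d_0^{0.997}\,\zeta_K(2)}
\prod_\p\rho(q)\prod_{\p\in T}\min(1,b(q)).
$$
By \eqref{AF} and Proposition \ref{classbound},
$$
\frac{h_2^+}{\zeta_K(2)}\prod_\p\rho(q)\le2^{N/2}\exp\Bigl(1.004\Delta+\sum_\p l(q)\Bigr),
$$
where
$$
l(q)=\log\rho(q)+\log\Bigl(1+\frac1Q\Bigr)+\log\Bigl(1-\frac1{q^2}\Bigr)-\frac{2\log Q}{Q^2-1}.
$$

We claim that
\begin{equation}\label{local}
l(q)\le0.98\,\frac{\log q}{Q-1}.
\end{equation}
For $q=2$ we have $\rho=2.7491\ldots$, and the two sides are $0.667\ldots$ and $0.677\ldots$.
For $q=3$ we have $\rho=1.617\ldots$, and they are $0.376\ldots$ and $0.536\ldots$. For $q\ge4$
we have $\rho(q)=Q/(Q-1)$, because $b(4)<1.21$ and $b(q)<1$ when $q\ge5$. Using
$\log Q\ge1+1/Q$, we then find
$$
(Q-1)\,l(q)\le2(Q-1)\log\Bigl(1+\frac1Q\Bigr)-\frac{2\log Q}{Q+1}\le2-\frac4Q .
$$
This is less than $0.98\log q$ for $q=4,5,7$, and $0.98\log q>2$ for $q\ge8$. So
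\eqref{local} holds.

By \eqref{local} and Proposition \ref{classbound}, $\sum_\p l(q)\le0.98\Delta$. We also have
$$
\log(4\sqrt2\,\pi^2)-0.997\log60<-0.059,\qquad 1.004+0.98-2\cdot0.997=-0.01 .
$$
Altogether,
\begin{equation}\label{master}
\Theta\le146\,N^{7/2}\exp\bigl(2004-0.059N-0.01\Delta\bigr)\prod_{\p\in T}\min(1,b(q)).
\end{equation}

The right-hand side is less than $1$ for $N\ge35\,000$, and in particular for
$n\ge35\,000$. If $\Theta\ge1$, then \eqref{master} bounds $N$ and $\Delta$, hence $d$. It also
bounds the norms of the primes of $T$, because $b(q)\to0$. This leaves finitely many
triples $(K,B,S)$. For each of them the groups $U$ are conjugate in $\widehat G$. They fall
into finitely many $G^+$-conjugacy classes, since $G^+\backslash\widehat G/U$ is finite.
Finally, the identifications of $B$ with $M_2(\R)$ at the split places, and the
orderings of these places, are finite in number up to conjugation in $\PSL_2(\R)^n$.
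\qed

\section{Hilbert modular varieties}\label{HMV}

It remains to pass from maximal lattices to their subgroups. If
$\Gamma'\subset\Gamma$ has finite index, the map between the Baily--Borel compactifications is
finite. Being of general type and having big cotangent bundle are both inherited by
generically finite covers. So $\HH^n/\Gamma'$ is pseudo-hyperbolic whenever $\HH^n/\Gamma$ is.

To treat the subgroups of the exceptional lattices, we use the \emph{Stuck--Zimmer
property}: every ergodic conjugation-invariant probability measure on the space of
subgroups of $\Gamma$ is carried by the trivial subgroup or by subgroups of finite
index. It holds for non-uniform irreducible lattices of $\PSL_2(\R)^n$, $n\ge2$, by
\cite{DGGHL}. It is needed only for part (2) of Theorem C.

\begin{lemma}\label{subgroups}
If $\Gamma$ has the Stuck--Zimmer property, then $\HH^n/\Gamma'$ is pseudo-hyperbolic for all
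but finitely many subgroups $\Gamma'\subset\Gamma$ of finite index.
\end{lemma}

\begin{proof}
Let $(\Gamma_i)$ be a sequence of distinct subgroups of finite index $k_i$. As $\Gamma$ is
finitely generated, $k_i\to\infty$. Consider a weak limit of the uniform measures on the
conjugates of $\Gamma_i$. It gives no mass to subgroups of finite index, since these are
isolated points. So it is carried by the trivial subgroup. This means that, for each
$\gamma\ne1$, the proportion $\phi_i(\gamma)$ of points of $\Gamma/\Gamma_i$ fixed by $\gamma$ tends
to $0$. Now $v(\Gamma_i)=k_iv(\Gamma)$, and $\Ell(\Gamma_i)$ is obtained by multiplying the term
of $\gamma$ in $\Ell(\Gamma)$ by $k_i\phi_i(\gamma)$. Hence $\Ell(\Gamma_i)=o(k_i)$.

At the cusps we use a cruder count. Let $\Pi_M$ be the set of $\nu\in\R_{>0}^n$ such that
$\pair\nu x\le1$ for some $x\in M^+$. It has a fundamental domain for $V$ which is a finite
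union of polytopes. In the proof of Proposition \ref{count}, we may simply require
that $P_\nu=0$ for $\nu=0$ and for all $\nu\in s\Pi_M$. So that proposition, and Theorem A,
remain true if $\cusp(\Gamma)$ is replaced by
$$
\cusp'(\Gamma)=\frac{(2n-1)!}{(n-1)!}\sum_{\text{cusps}}\covol(M)\vol(\Pi_M/V).
$$
The cusps $(M',V')$ of $\Gamma_i$ above a cusp $(M,V)$ of $\Gamma$ correspond to the orbits of
its stabilizer in $\Gamma/\Gamma_i$, and these orbits have $[M:M'][V:V']$ elements. It follows
that
$$
\sum_{(M',V')}\covol(M')\vol(\Pi_{M'}/V')=k_i\covol(M)\int_{\Pi_M/V}p_i(\nu)\,d\nu ,
$$
where $p_i(\nu)$ is the proportion of points of $\Gamma/\Gamma_i$ fixed by some translation
$x\in M^+$ with $\pair\nu x\le1$. For each $\nu$ there are finitely many such $x$, so
$p_i(\nu)\to0$. By dominated convergence, $\cusp'(\Gamma_i)=o(k_i)$. Thus the modified
criterion holds for large $i$.
\end{proof}

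\begin{proof}[Proof of Theorem C]
Take for the list the maximal lattices which violate \eqref{crit}. By Theorem B it is
finite up to conjugacy, and has no member with $n\ge35\,000$. Every irreducible lattice
lies in a maximal one, so Theorem A gives the first assertion and (1). Part (2)
follows by applying Lemma \ref{subgroups} to the non-uniform lattices of the list.
\end{proof}

The same proof gives (2) for compact quotients if the uniform lattices of the list
have the Stuck--Zimmer property. For recent work on that case see \cite{MY}, which we
do not use.

\begin{proof}[Proof of Theorem D]
The field $K$ is the invariant trace field of every lattice commensurable with
$\PSL_2(\cO_K)$. It suffices to exclude the invariant trace fields of the finitely many
lattices in the list of Theorem C.
\end{proof}

\end{document}
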